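# Positivity, the pentagon equation, and renormalization fixed points of matrix product density operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the renormalization fixed points of matrix product density operators, in the sense of Cirac, Pérez-García, Schuch and Verstraete. Every such fixed point is a string-net boundary state. Up to one isometry on each bond, it is a product of local positive weights and a topological symmetry operator on an anyon chain of a unitary multifusion category. We also determine exactly which of these data occur. The fixed-point equations give a pentagon equation, but they give no unit object, no duals and no antipode. We show that positivity and finiteness supply a unit and duals in a possibly larger category. Along the way, we prove a Rees–Suschkewitsch theorem for unitary solutions of the pentagon equation.

## 1. Introduction

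A topologically ordered state in two dimensions can be described from the bulk or from the boundary. The bulk description starts from a unitary fusion category and builds a Levin–Wen model [LW05]. The boundary description starts from the mixed state that a tensor network induces on the edge of a region [CPSV11], which is a matrix product density operator. Boundaries of Levin–Wen models are fixed points of renormalization. This article proves the converse: every fixed point comes from such a bulk.

### 1.1. Renormalization fixed points

A *tensor* is a $D\times D$ matrix $M=(M_{ij})$ with entries in $\operatorname{End}(H)$, where $H$ is a finite-dimensional Hilbert space. Put
$$M^{(N)}_{ij}=\sum_{k_1,\dots,k_{N-1}}M_{ik_1}\otimes\cdots\otimes M_{k_{N-1}j},\qquad \rho_N=\sum_iM^{(N)}_{ii}.$$
The tensor *generates a matrix product density operator* (MPDO) if $\rho_N\ge0$ for all $N$. It is a *renormalization fixed point* if there are quantum channels $\mathcal T,\mathcal S$ with $\mathcal T(M_{ij})=M^{(2)}_{ij}$ and $\mathcal S(M^{(2)}_{ij})=M_{ij}$ for all $i,j$.

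This definition is due to Cirac, Pérez-García, Schuch and Verstraete [CPSV17]. They reduced it to a system of fusion-like equations (Fact 2.2.1) and observed that string-net boundaries solve them. They left the general solution open. In particular, their structure constants $c^{(L)}_{\alpha\beta\gamma}$ may depend on a length $L$, unlike the multiplicities of a fusion category.

Ruiz-de-Alarcón, Garre-Rubio, Molnár and Pérez-García [RGMP24] constructed fixed points from C\*-weak Hopf algebras [BNS99]. Liu, Molnár, Sun, Verstraete, Kato and Lootens [LMS+25] then found fixed points outside that framework, whose fusion rules have no unit. They related their guiding example to the boundary of the double semion model. These are the closest earlier results known to us. They construct fixed points, and we know of no earlier classification.

### 1.2. Positivity

Our method resembles Wesley's treatment of unitary topological quantum field theories (TQFTs) [Wes26]. There one starts with a trace that is positive on balls, and one glues by inserting an orthogonal basis along the cut. Positivity and finiteness then give semisimplicity, a spanning set for the glued space, and a dimension formula. Duals are part of the input.

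Our proof has three analogous steps, with the renormalization channel in place of the trace, and obtains duals as output. Positivity produces two semisimple algebras at the edges of a site (§3.1). Inserting a basis shows that a gluing map is onto, and a dimension count shows that it is bijective (§3.2). This bijectivity is what makes the category rigid (§4).

Several ideas are borrowed.

- Splitting a site into commuting halves is in the spirit of Bravyi–Vyalyi [BV05].
- Deducing cancellation from a faithful invariant state is familiar from finite quantum groups [VD97].
- The averaging in §4.4 is a form of Ocneanu rigidity [ENO05]. Reutter used rigidity in a similar way to remove positive automorphisms [Reu23].

### 1.3. Boundary data

**Definition A (Boundary datum).** A *boundary datum* consists of the following.

1. A unitary multifusion category $\mathcal D$, and finite unitary left $\mathcal D$-module categories $\mathcal M$ and $\mathcal N$.
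2. Module †-functors $P\colon\mathcal M\to\mathcal D$ and $R\colon\mathcal M\to\mathcal N$, and a †-functor $U\colon\mathcal N\to\mathsf{Hilb}$. We require $R$ to be faithful and $P$ to be *dominant*, meaning that every simple object of $\mathcal D$ is a summand of some $P(x)$.
3. Isometries $u_{x,n}\colon P(x)\triangleright n\to R(x)\otimes U(n)$, natural in $n$ and module-natural in $x$.
4. A positive invertible module-natural transformation $\sigma\colon P\Rightarrow P$.
5. For each simple $\alpha\in\mathcal M$, a positive-definite matrix $\mu_\alpha$ on a nonzero Hilbert space $I_\alpha$. The traces $m_\alpha=\operatorname{tr}\mu_\alpha$ must satisfy
$$m_\gamma=\sum_{\alpha,\beta}m_\alpha m_\beta\operatorname{tr}\big(\sigma_\alpha\triangleright\beta\ \big|\ \operatorname{Hom}(\gamma,P(\alpha)\triangleright\beta)\big).\tag{1}$$

Write $\mathcal Z=\operatorname{End}_{\mathcal D}(\mathcal N)$ for the dual unitary multifusion category. For $Y\in\mathcal D$, the Hilbert space of the *anyon ring* is
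$$\mathcal H(Y)=\bigoplus_{n\in\operatorname{Irr}\mathcal N}\operatorname{Hom}(n,Y\triangleright n).$$
An object $z\in\mathcal Z$ acts on it by the *topological symmetry operator*
$$O_z\xi=\sum_{n'\in\operatorname{Irr}\mathcal N}\sum_e(1_Y\triangleright e^\dagger)\circ z(\xi)\circ e\qquad(\xi\colon n\to Y\triangleright n),$$
where $e$ runs over an orthonormal basis of $\operatorname{Hom}(n',zn)$. These are the matrix product operators that live on the boundary of a string-net tensor network [BMW+17, LFH+21]. It is standard that they commute with $\operatorname{End}(Y)$ and form a \*-representation of the finite-dimensional C\*-algebra $K_0(\mathcal Z)\otimes\mathbb C$.

In §5.1 we attach to a boundary datum and an object $z\in\mathcal Z$ an explicit tensor $M^z$ on $\bigoplus_\alpha I_\alpha\otimes UR(\alpha)$.

### 1.4. Outline and main results

**Theorem B (Classification of fixed points).** *Let $M$ be a tensor in canonical form that generates an MPDO and is a renormalization fixed point. Up to an isometry of the physical space and a change of basis of $\mathbb C^D$, we have $M=M^z$ for some boundary datum and some $z\in\mathcal Z$.*

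*Conversely, every $M^z$ is a renormalization fixed point. It generates an MPDO if and only if $[z]\geq0$ in $K_0(\mathcal Z)\otimes\mathbb C$. Its density operators are*
$$\rho_N=J_N\,\varpi^{\otimes N}O_z\,J_N^\dagger,\tag{2}$$
*where $Y=\bigoplus_\alpha I_\alpha\otimes P(\alpha)$ and $\varpi=\bigoplus_\alpha\mu_\alpha\otimes\sigma_\alpha\in\operatorname{End}(Y)$. The isometry $J_N\colon\mathcal H(Y^{\otimes N})\to H^{\otimes N}$ applies $u$ once on each bond.*

The case $\mathcal M=\mathcal D$, $P=\mathrm{id}$ contains the usual string-net boundaries. A general $P$ places an extra anyon on every bond, and this is how the unit can disappear from the fusion rules.

The same proof classifies solutions of the pentagon equation. A *unitary semigroup category* is a finite semisimple C\*-category with a bilinear †-functor $\otimes$ and a unitary associator satisfying the pentagon equation. No unit or duals are assumed. We call it *stationary* if two conditions hold:

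- its real Grothendieck ring contains an idempotent with strictly positive coefficients;
- every simple object has a nonzero product with some object on each side.

**Theorem C (Unitary solutions of the pentagon equation).** *Every stationary unitary semigroup category $\mathcal C$ is a module category over a unitary multifusion category $\mathcal D$, and there is a dominant module †-functor $P\colon\mathcal C\to\mathcal D$ such that*
$$x\otimes y\cong P(x)\triangleright y$$
*unitarily and compatibly with associators.*

This is a categorical form of the Rees–Suschkewitsch theorem [Ree40], with $P$ as the sandwich matrix. The case of one simple object is that of finite-dimensional multiplicative unitaries, treated by Baaj and Skandalis [BS93].

In §2 we turn a fixed point into an algebraic structure. In §3 we prove the gluing lemma, in §4 we construct the boundary datum, and in §5 we prove Theorem B. In §6 we prove Theorem C, compute the structure constants $c^{(L)}$, and identify the bulk TQFT. We classify the fixed points themselves; their equivalence under shallow circuits of channels is not addressed.

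## 2. From tensors to algebras

### 2.1. Conventions

All Hilbert spaces and C\*-algebras are finite-dimensional, and modules over C\*-algebras are \*-representations. Subscripts such as $Q_{12}$ indicate tensor legs. A positive map is *faithful* if it kills no nonzero positive element. The linear span of the Kraus operators of a completely positive map does not depend on the Kraus decomposition.

For a functional $\omega$, write $M(\omega)=(\omega(M_{ij}))$. *Canonical form* is meant as in [CPSV17]. It implies that the matrices $M(\omega)$ are simultaneously block diagonal, with nonzero irreducible blocks.

We use the standard theory of module categories over multifusion categories [ENO05, EGNO15]. In particular, categories of module functors are semisimple, and adjoints of module functors are module functors.

### 2.2. Renormalization algebras

Our starting point is the following published result.

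**Fact 2.2.1** ([CPSV17, Prop. 4.13 and Thm. 4.14]). Let $M$ be as in the first part of Theorem B. There are finitely many Hilbert spaces $K_\alpha$, matrices $M^\alpha_{ij}\in\operatorname{End}(K_\alpha)$, and positive-definite matrices $\mu_\alpha$ on spaces $I_\alpha$, with the following properties.

- **(F1)** $M_{ij}=\bigoplus_\alpha\mu_\alpha\otimes M^\alpha_{ij}$ on a subspace $\bigoplus_\alpha I_\alpha\otimes K_\alpha$ of $H$, and $M_{ij}$ vanishes on its orthogonal complement.
- **(F2)** The $M^\alpha$ form a basis of normal tensors. In particular, put $A=\bigoplus_\alpha\operatorname{End}(K_\alpha)$ and $M^\circ_{ij}=\bigoplus_\alpha M^\alpha_{ij}$. Then for some $\ell$ the products of $\ell$ entries of $M^\circ$ span $A$.
- **(F3)** There are isometries $W_{\alpha\beta}\colon\bigoplus_\gamma V^\gamma_{\alpha\beta}\otimes K_\gamma\to K_\alpha\otimes K_\beta$ and positive-definite matrices $\chi^\gamma_{\alpha\beta}$ on $V^\gamma_{\alpha\beta}$ with
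$$\sum_kM^\alpha_{ik}\otimes M^\beta_{kj}=W_{\alpha\beta}\Big(\bigoplus_\gamma\chi^\gamma_{\alpha\beta}\otimes M^\gamma_{ij}\Big)W_{\alpha\beta}^\dagger .$$
- **(F4)** The traces $m_\alpha=\operatorname{tr}\mu_\alpha$ satisfy $m_\gamma=\sum_{\alpha,\beta}m_\alpha m_\beta\operatorname{tr}\chi^\gamma_{\alpha\beta}$.

**Definition 2.2.2.** A *renormalization algebra* is a C\*-algebra $A$ with maps $\Delta\colon A\to A\otimes A$ and $\Phi\colon A\otimes A\to A$ satisfying the following conditions. Write $Q=\Delta(1)$.

- **(R1)** $\Delta$ is a coassociative \*-homomorphism.
- **(R2)** $\Phi$ is unital, completely positive, associative and faithful on $Q(A\otimes A)Q$, and $\Phi\Delta=\mathrm{id}$.
- **(R3)** The maps $E_L=\Phi(\,\cdot\otimes1)$ and $E_R=\Phi(1\otimes\cdot\,)$ are faithful.

Since $\Phi\Delta=\mathrm{id}$, the algebra $\Delta(A)$ lies in the multiplicative domain of $\Phi$. Thus
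$$\Phi(\Delta(a)\,c\,\Delta(b))=a\,\Phi(c)\,b.\tag{3}$$

Given the data of Fact 2.2.1, define
$$\Delta(a)=\bigoplus_{\alpha,\beta}W_{\alpha\beta}\Big(\bigoplus_\gamma1\otimes a_\gamma\Big)W_{\alpha\beta}^\dagger,\qquad \chi=\bigoplus_{\alpha,\beta}W_{\alpha\beta}\Big(\bigoplus_\gamma\chi^\gamma_{\alpha\beta}\otimes1\Big)W_{\alpha\beta}^\dagger.$$
The element $\chi$ is positive, has support $Q$, and commutes with $\Delta(A)$. Property (F3) reads
$$\sum_kM^\circ_{ik}\otimes M^\circ_{kj}=\chi\,\Delta(M^\circ_{ij}).\tag{4}$$
Regard $m=\bigoplus_\alpha m_\alpha$ as a central element of $A$, and define $\Phi$ by
$$\operatorname{Tr}\big(m\,\Phi(c)\,a\big)=\operatorname{Tr}\big((m\otimes m)\,\chi\,c\,\Delta(a)\big)\qquad(a\in A,\ c\in A\otimes A).\tag{5}$$

**Proposition 2.2.3.** *The triple $(A,\Delta,\Phi)$ is a renormalization algebra, and*
$$\chi_{12}\,(\Delta\otimes\mathrm{id})(\chi)=\chi_{23}\,(\mathrm{id}\otimes\Delta)(\chi).\tag{6}$$

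*Proof.* *(R1) and (6).* Let $\chi',\chi''$ be the two sides of (6), and put $\pi'=(\Delta\otimes\mathrm{id})\Delta$ and $\pi''=(\mathrm{id}\otimes\Delta)\Delta$. The element $\chi'$ is a product of two commuting positive elements. It commutes with $\pi'(A)$ and has support $\pi'(1)$. The same holds for $\chi''$ and $\pi''$.

Computing three sites in two ways with (4) gives $\chi'\pi'(M^\circ_{ij})=\chi''\pi''(M^\circ_{ij})$. Multiplying $\ell$ such equations and using (F2), we get $\chi'^\ell\pi'(a)=\chi''^\ell\pi''(a)$ for all $a\in A$. Taking $a=1$ gives $\chi'=\chi''$, and then $\pi'=\pi''$.

*(R2).* The block $\Phi(c)_\gamma$ is obtained from the operators $W_{\alpha\beta}^\dagger cW_{\alpha\beta}$ by tracing out $V^\gamma_{\alpha\beta}$ against the positive-definite weight $m_\alpha m_\beta\chi^\gamma_{\alpha\beta}/m_\gamma$ and summing over $\alpha,\beta$. So $\Phi$ is completely positive, and it is faithful on $Q(A\otimes A)Q$. By (F4), it is unital and $\Phi\Delta=\mathrm{id}$. Applying (5) twice gives
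$$\operatorname{Tr}\big(m\,\Phi(\Phi\otimes\mathrm{id})(c)\,a\big)=\operatorname{Tr}\big(m^{\otimes3}\chi'\,c\,\pi'(a)\big).$$
The other bracketing gives the same expression with $\chi'',\pi''$. Hence $\Phi$ is associative.

*(R3).* Suppose $a\ge0$ and $E_L(a)=0$. Then $(a\otimes1)Q=0$, so (4) gives $\sum_kaM^\circ_{ik}\otimes M^\circ_{kj}=0$. Hence the matrix $(\omega(aM^\circ_{ik}))$ annihilates the range of $M^\circ(\omega')$ for all functionals $\omega,\omega'$. These ranges span $\mathbb C^D$, by canonical form. So $aM^\circ_{ik}=0$ for all $i,k$, and $a=0$ by (F2).

The proof for $E_R$ is the same, using that the matrices $M^\circ(\omega')$ have no common kernel. ∎

### 2.3. Two lemmas on expectations

The first lemma is standard; see [CE77].

**Lemma 2.3.1.** *Let $E$ be a faithful, idempotent, unital completely positive map on a C\*-algebra. If $a=a^*$ and $E(a)\ge a$, then $E(a)=a$. The range of $E$ is a C\*-subalgebra, and $E$ is a conditional expectation onto it. The same statements hold for $\mathrm{id}\otimes E$.*

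*Proof.* The positive element $E(a)-a$ is killed by $E$, so it vanishes. If $l$ is in the range, the Schwarz inequality gives $E(l^*l)\ge l^*l$, so equality holds. Thus the range is a subalgebra contained in the multiplicative domain of $E$.

For a faithful state $\omega$, the functional $\operatorname{Tr}\otimes\,\omega E$ is faithful and invariant under $\mathrm{id}\otimes E$. So $\mathrm{id}\otimes E$ is faithful too. ∎

**Lemma 2.3.2.** *Let $E\colon\mathfrak B\to\mathfrak K$ be a faithful conditional expectation onto a unital subalgebra. Let $S$ be a simple $\mathfrak B$-module and $K$ a $\mathfrak K$-module. Then the Kraus operators of*
$$\operatorname{End}(S)\subset\mathfrak B\xrightarrow{E}\mathfrak K\to\operatorname{End}(K)$$
*span $\operatorname{Hom}_{\mathfrak K}(S,K)$.*

*Proof.* Write $S=\bigoplus_nn\otimes S_n$ and $K=\bigoplus_nn\otimes K_n$, where $n$ runs over the simple $\mathfrak K$-modules. Since $E$ is a positive $\mathfrak K$-bimodule map, its component in $\operatorname{End}(n)$ is compression to $n\otimes S_n$ followed by a partial trace against some $\tau_n\ge0$. Faithfulness makes $\tau_n$ invertible. The Kraus operators can therefore be taken to be $1_n\otimes|k\rangle\langle s|\tau_n^{1/2}$, with $k$ and $s$ running over orthonormal bases. ∎

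## 3. Gluing

Throughout §§3–4, $(A,\Delta,\Phi)$ is a renormalization algebra.

### 3.1. The edge algebras

Associativity of $\Phi$ makes $E_L$ and $E_R$ idempotent. By Lemma 2.3.1, they are conditional expectations onto subalgebras $\mathfrak L$ and $\mathfrak R$. These are the observables at the left and right edges of a site. Put $Q_{123}=(\Delta\otimes\mathrm{id})(Q)=(\mathrm{id}\otimes\Delta)(Q)$.

**Lemma 3.1.1.**

1. *For $l\in\mathfrak L$ and $r\in\mathfrak R$,*
$$\Delta(l)=(l\otimes1)Q=Q(l\otimes1),\qquad\Delta(r)=(1\otimes r)Q=Q(1\otimes r).$$
*The algebras $\mathfrak L$ and $\mathfrak R$ commute.*
2. *$Q\in\mathfrak R\otimes\mathfrak L$ and $Q_{123}=Q_{12}Q_{23}$.*
3. *$\Phi(A\otimes\mathfrak L)=\mathfrak L$.*

*Proof.* (1) Put $c=(l\otimes1)Q-\Delta(l)$. By (3), each of the four terms of $\Phi(c^*c)$ equals $\pm l^*l$, and they cancel. Since $c^*c\in Q(A\otimes A)Q$, we get $c=0$. Taking adjoints gives the second equality, and the statement for $r$ is symmetric. Now $\Delta(lr)=(l\otimes r)Q=\Delta(rl)$, and $\Delta$ is injective.

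(2) We have $(\mathrm{id}\otimes\Delta)(Q)=Q_{123}\le Q_{12}$. Applying $\mathrm{id}\otimes\Phi$ gives $Q\le(\mathrm{id}\otimes E_L)(Q)$. By Lemma 2.3.1 this is an equality, so $Q\in A\otimes\mathfrak L$. Symmetrically, $Q\in\mathfrak R\otimes A$. Part (1) now gives $(\mathrm{id}\otimes\Delta)(Q)=Q_{12}Q_{23}$.

(3) Associativity gives $\Phi(a\otimes l)=\Phi(a\otimes\Phi(l\otimes1))=E_L(\Phi(a\otimes l))$. Also $\Phi(l\otimes1)=l$. ∎

Let $\mathcal C$ be the category of $A$-modules. We write $K_x$ for the Hilbert space of $x\in\mathcal C$, and $\alpha,\beta,\gamma$ for simple objects. Define
$$x\otimes y=Q(K_x\otimes K_y),$$
with $A$ acting through $\Delta$. Both triple products equal $Q_{123}(K_x\otimes K_y\otimes K_w)$. So $\mathcal C$ is a unitary semigroup category with identity associator.

Let $\mathcal N$ be the category of $\mathfrak L$-modules, and let $R\colon\mathcal C\to\mathcal N$ be restriction. For $x\in\mathcal C$, define an endofunctor of $\mathcal N$ by
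$$F_x(n)=Q(K_x\otimes n),$$
with $\mathfrak L$ acting on the first factor. This makes sense by Lemma 3.1.1, which also gives
$$R(x\otimes y)=F_x(Ry),\qquad F_xF_y=F_{x\otimes y}.$$

### 3.2. The gluing map

For $x,y\in\mathcal C$ and a simple object $n\in\mathcal N$, consider the map
$$\theta\colon\bigoplus_\beta\operatorname{Hom}_A(x\otimes\beta,y)\otimes\operatorname{Hom}_{\mathfrak L}(n,R\beta)\longrightarrow\operatorname{Hom}_{\mathfrak L}(F_xn,Ry),\qquad f\otimes\xi\mapsto f\circ F_x(\xi).\tag{7}$$

**Lemma 3.2.1 (Spanning).** *The map $\theta$ is surjective.*

*Proof.* By additivity we may take $x=\alpha$ simple. Consider the algebras
$$\mathfrak B=Q(A\otimes A)Q=\bigoplus_{\alpha,\beta}\operatorname{End}(K_{\alpha\otimes\beta}),\qquad\mathfrak B_0=Q(A\otimes\mathfrak L)Q=\bigoplus_{\alpha,n}\operatorname{End}(F_\alpha n).$$
Identify $A$ with $\Delta(A)$. Then $\Phi$ is a faithful conditional expectation $\mathfrak B\to A$. By Lemma 3.1.1, it restricts to a faithful conditional expectation $\mathfrak B_0\to\mathfrak L$.

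We compute the Kraus operators of $\Phi\colon\operatorname{End}(F_\alpha n)\to\operatorname{End}(K_y)$ in two ways.

First, Lemma 2.3.2 applied to $\mathfrak B_0\to\mathfrak L$ says that they span $\operatorname{Hom}_{\mathfrak L}(F_\alpha n,Ry)$.

Second, factor the map through $\mathfrak B$. The inclusion $\operatorname{End}(F_\alpha n)\to\mathfrak B$ has Kraus operators $F_\alpha(\xi)$, where $\xi$ runs over orthonormal bases of the spaces $\operatorname{Hom}_{\mathfrak L}(n,R\beta)$. By Lemma 2.3.2, the map $\Phi\colon\operatorname{End}(K_{\alpha\otimes\beta})\to\operatorname{End}(K_y)$ has Kraus operators $f\in\operatorname{Hom}_A(\alpha\otimes\beta,y)$. So the composite has Kraus operators $f\circ F_\alpha(\xi)$, and these lie in the image of $\theta$. ∎

**Proposition 3.2.2 (Dimension count).** *The map $\theta$ is bijective.*

*Proof.* Define nonnegative matrices
$$\mathsf N_{\gamma\beta}=\sum_\alpha\dim\operatorname{Hom}(\alpha\otimes\beta,\gamma),\qquad\mathsf F_{n'n}=\sum_\alpha\dim\operatorname{Hom}(F_\alpha n,n'),\qquad\mathsf R_{n\beta}=\dim\operatorname{Hom}(n,R\beta).$$
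They satisfy $\mathsf{RN}=\mathsf{FR}$. Take $x=\bigoplus_\alpha\alpha$ and $y=\gamma$. The source and target of (7) have dimensions $(\mathsf{RN}^T)_{n\gamma}$ and $(\mathsf F^T\mathsf R)_{n\gamma}$. By Lemma 3.2.1, the matrix $\mathsf K=\mathsf{RN}^T-\mathsf F^T\mathsf R$ is nonnegative. It suffices to show that $\mathsf K=0$.

*The shape of $\mathsf N$.* By (3), $E_R$ preserves the center of $A$. It restricts there to a faithful conditional expectation on a commutative algebra, so it averages over the classes of a partition of the labels. Let $1_\beta$ be the central projection of the label $\beta$. By Lemma 2.3.2, the $\gamma$-component of $E_R(1_\beta)$ is nonzero exactly when $\mathsf N_{\gamma\beta}>0$. Hence $\mathsf N$ is block diagonal, with strictly positive blocks.

*Perron–Frobenius.* Fix a block $\mathcal I$. Choose vectors $p,t$ that are strictly positive on $\mathcal I$ and zero elsewhere, with $\mathsf Np=\lambda p$ and $\mathsf N^Tt=\lambda t$. Then $v=\mathsf Rp\ge0$ satisfies $\mathsf Fv=\lambda v$, so
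$$v^T\mathsf Kt=\lambda\,v^T\mathsf Rt-\lambda\,v^T\mathsf Rt=0.$$
Thus $\mathsf K_{n\gamma}=0$ whenever $\gamma\in\mathcal I$ and $v_n>0$.

If $v_n=0$, then $\mathsf R_{n\beta}=0$ for all $\beta\in\mathcal I$. In that case $(\mathsf{RN}^T)_{n\gamma}=0$ for $\gamma\in\mathcal I$, and again $\mathsf K_{n\gamma}=0$. ∎

## 4. From algebras to categories

### 4.1. Adjoints

A *right module functor* on $\mathcal C$ is a linear functor $G\colon\mathcal C\to\mathcal C$ with natural isomorphisms $s_{y,w}\colon G(y)\otimes w\to G(y\otimes w)$ satisfying
$$s_{y,w\otimes w'}=s_{y\otimes w,w'}(s_{y,w}\otimes1).$$
Morphisms are natural transformations compatible with $s$. Each $L_x=x\otimes-$ is a right module functor with $s=\mathrm{id}$. For any $G$, the maps $s$ give an isomorphism of module functors
$$L_{G(x)}\cong G\circ L_x.\tag{8}$$

Let $G_x$ be the right adjoint of the linear functor $L_x$, with counit $\varepsilon$. Let
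$$\lambda_{y,w}\colon G_x(y)\otimes w\to G_x(y\otimes w)$$
be the mate of $\varepsilon_y\otimes1_w$. As usual for mates, $\lambda$ is associative, and the unit and counit are compatible with it. The only issue is invertibility.

**Proposition 4.1.1.** *The maps $\lambda_{y,w}$ are invertible. Hence $G_x$ is right adjoint to $L_x$ as a module functor.*

*Proof.* Let $F_x^*$ be the right adjoint of $F_x$, and let $\theta_y\colon RG_xy\to F_x^*Ry$ be the mate of $R\varepsilon_y$. Applying $\operatorname{Hom}(n,-)$ to $\theta_y$ gives the map (7). So $\theta_y$ is an isomorphism, by Proposition 3.2.2.

The algebra $\mathfrak R$ acts by $\mathfrak L$-linear maps on $RG_xy$ and on $Ry$, and hence on $F_x^*Ry$. Since $\varepsilon_y$ is $A$-linear and $\Delta(r)=(1\otimes r)Q$, we have $\varepsilon_y\circ F_x(r)=r\circ\varepsilon_y$. Therefore $\theta_y$ commutes with $\mathfrak R$.

Because $Q\in\mathfrak R\otimes A$, the isomorphism
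$$\theta_y\otimes1\colon RG_xy\otimes K_w\to F_x^*(Ry\otimes K_w)$$
commutes with $Q$. It restricts to an isomorphism $R(G_xy\otimes w)\to F_x^*R(y\otimes w)$ between the ranges of $Q$.

This restriction is the mate of $R(\varepsilon_y\otimes1_w)$, so it equals $\theta_{y\otimes w}\circ R\lambda_{y,w}$. Hence $R\lambda_{y,w}$ is invertible, and so is $\lambda_{y,w}$. ∎

### 4.2. The multifusion category $\mathcal D$

The adjoint of a module-natural transformation $L_x\to L_{x'}$ is again module-natural. Let $\mathcal D$ be the C\*-category of orthogonal summands of the $L_x$ in the category of right module functors. It is semisimple with finitely many simple objects. It is closed under composition, because $L_xL_y=L_{x\otimes y}$.

**Theorem 4.2.1.** *There are an object $v\in\mathcal C$ and a module-natural isometry $\eta\colon\mathrm{id}\to L_v$. The category $\mathcal D$ is a unitary multifusion category, and $\mathcal C$ is a unitary $\mathcal D$-module category. The functor $P(x)=L_x$ is a dominant module †-functor, and $x\otimes y=P(x)\triangleright y$.*

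*Proof.* *The unit.* Put $X=\bigoplus_\alpha\alpha$ and $v=G_X(X)$. By Proposition 4.1.1 and (8), the unit of the adjunction is a module-natural map $\mathrm{id}\to G_XL_X\cong L_v$. By (R3), $X\otimes\beta\ne0$ for every $\beta$, so this map is injective. Its adjoint is module-natural, since both functors have identity structure maps. Its polar part is the required $\eta$. Thus $\mathrm{id}$ belongs to $\mathcal D$.

*Duals.* Any right module functor $G$ is now a retract of $GL_v\cong L_{G(v)}$. An idempotent in the C\*-algebra $\operatorname{End}(L_{G(v)})$ is equivalent to a projection, so $G$ is isomorphic to an object of $\mathcal D$. This applies to $G_x$. So each $L_x$ has a dual on one side in $\mathcal D$, and therefore so does each summand of $L_x$. Applying $\dagger$ to the duality morphisms gives duals on the other side.

*The module structure.* The category $\mathcal D$ acts on $\mathcal C$ by evaluation. For $G\in\mathcal D$, the isomorphism (8) is unitary, and it makes $P$ a module functor. Dominance holds by the definition of $\mathcal D$. ∎

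### 4.3. The module category $\mathcal N$

Let $U\colon\mathcal N\to\mathsf{Hilb}$ be the forgetful functor, and let $u_{x,n}$ be the inclusion $F_x(n)\subset K_x\otimes n=R(x)\otimes U(n)$.

**Proposition 4.3.1.** *The functors $F_x$ extend to a unitary action of $\mathcal D$ on $\mathcal N$ with $P(x)\triangleright n=F_x(n)$. For this action, $R$ is a module functor and $u$ is module-natural in $x$.*

*Proof.* A natural transformation $t\colon L_x\to L_{x'}$ is given by an element $t=QtQ$ of $\operatorname{Hom}(K_x,K_{x'})\otimes A$. Module-naturality says that
$$(\mathrm{id}\otimes\Delta)(t)=t_{12}Q_{123}.$$
Apply $\mathrm{id}\otimes\Phi$ and use (3). This gives $t=(\mathrm{id}\otimes E_L)(t)\,Q$, so $t\in\operatorname{Hom}(K_x,K_{x'})\otimes\mathfrak L$. In the same way, $\eta\in K_v\otimes\mathfrak L$.

Consequently $t$ defines maps $F_x(n)\to F_{x'}(n)$ that are natural in $n\in\mathcal N$, and $\eta$ defines natural maps $n\to F_v(n)$. For $n=Ry$ these are $Rt_y$ and $R\eta_y$. So for such $n$ they are $\mathfrak L$-linear, and they respect composition, adjoints and tensor products.

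Every $n$ is a summand of some $Ry$, so the same holds for all $n$. Passing to summands of the $L_x$ gives the action, which is unital by means of $\eta$. The identity $R(x\otimes y)=F_x(Ry)$ makes $R$ a module functor.

Finally, $u_{y\otimes x,n}$ and $F_y(u_{x,n})$ are both the inclusion
$$Q_{123}(K_y\otimes K_x\otimes n)\subset Q(K_y\otimes K_x)\otimes n.$$
This is module-naturality for the objects $L_y$. For their summands it follows from naturality of $u$ in $x$. ∎

### 4.4. The weights

**Lemma 4.4.1.** *On $Q(A\otimes A)Q$ we have $(\mathrm{id}\otimes\Phi)(\Delta\otimes\mathrm{id})=\Delta\Phi$.*

*Proof.* Let $\Psi$ be the left side. By (3), it maps $Q(A\otimes A)Q$ to itself. Associativity, coassociativity and $\Phi\Delta=\mathrm{id}$ give
$$\Psi^2=\big(\mathrm{id}\otimes\Phi(\Phi\otimes\mathrm{id})\big)\big((\mathrm{id}\otimes\Delta)\Delta\otimes\mathrm{id}\big)=\Psi.$$

*The range of $\Psi$ does not depend on the cut.* Fix a faithful state $\omega$ on $A$. Put $\omega_2=\omega\Phi$ and $\omega_3=\omega_2(\mathrm{id}\otimes\Phi)=\omega_2(\Phi\otimes\mathrm{id})$. The state $\omega_3$ is faithful on $Q_{123}A^{\otimes3}Q_{123}$.

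Let $k=\Psi(c)$, and put $k'=(\Delta\otimes\mathrm{id})k$ and $k''=(\mathrm{id}\otimes\Delta)k$. Then
$$\omega_3(k'^*k')=\omega_3(k''^*k'')=\omega_2(k^*k),\qquad\omega_3(k''^*k')=\omega_2(k^*\Psi(k))=\omega_2(k^*k).$$
Hence $\omega_3\big((k'-k'')^*(k'-k'')\big)=0$, and $k'=k''$.

*Descent.* The operators $a_y=\eta_y^\dagger k\eta_y$ are natural in $y$, so they define an element $a\in A$. On $y\otimes w$ we have
$$\Delta(a)=\eta_{y\otimes w}^\dagger k''\eta_{y\otimes w}=(\eta_y\otimes1)^\dagger k'(\eta_y\otimes1)=k,$$
because $\eta_y$ is an $A$-linear isometry. Finally, $a=\Phi(k)=\Phi(c)$ by associativity. ∎

Now return to the algebra of a fixed point. For a self-adjoint central element $\kappa\in A$, we may replace $M^\circ$ by $e^\kappa M^\circ$ and $\mu$ by $e^{-\kappa}\mu$. This preserves $M$, $\Delta$ and (F1)–(F4). It replaces $\chi$ by $(e^\kappa\otimes e^\kappa)\,\chi\,\Delta(e^{-\kappa})$.

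**Proposition 4.4.2.** *After such a rescaling, there is a positive invertible module-natural transformation $\sigma\colon P\Rightarrow P$ such that $\chi$ acts on $x\otimes y$ as $\sigma_x\triangleright y$.*

*Proof.* Let $h=\log\chi$, computed on the support $Q$. The factors on each side of (6) commute, so
$$h_{12}Q_{123}+(\Delta\otimes\mathrm{id})h=h_{23}Q_{123}+(\mathrm{id}\otimes\Delta)h.\tag{9}$$
Put $\kappa=\Phi(h)$. It is self-adjoint, and it is central by (3). Apply $\mathrm{id}\otimes\Phi$ to (9) and use Lemma 4.4.1. The result is
$$(\mathrm{id}\otimes E_L)(h)+\Delta(\kappa)=(1\otimes\kappa)Q+h.$$
After rescaling by $\kappa$, the new logarithm is
$$h+(\kappa\otimes1+1\otimes\kappa)Q-\Delta(\kappa)=(\mathrm{id}\otimes E_L)(h)+(\kappa\otimes1)Q.$$
So we may assume that $h\in A\otimes\mathfrak L$.

By Lemma 3.1.1, we then have $(\mathrm{id}\otimes\Delta)h=h_{12}Q_{123}$. Since $h$ commutes with $\Delta(A)$, this says that $\chi$ defines an endomorphism $\sigma_x$ of the module functor $L_x$, naturally in $x$.

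Equation (9) now reduces to $(\Delta\otimes\mathrm{id})h=h_{23}Q_{123}$, which says that $\sigma_{y\otimes x}=L_y(\sigma_x)$. This is module-naturality for the objects $L_y$. For their summands it follows from naturality of $\sigma$. ∎

With $\mathcal M=\mathcal C$, we have now constructed a boundary datum from $M$. Condition (1) is (F4).

## 5. From categories to tensors

### 5.1. The tensor $M^z$

Fix any boundary datum. Put
$$x\otimes y=P(x)\triangleright y,\qquad K_x=UR(x),\qquad A=\operatorname{End}(UR)=\bigoplus_\alpha\operatorname{End}(K_\alpha).$$
The maps $W_{x,y}=U(u_{x,Ry})\colon K_{x\otimes y}\to K_x\otimes K_y$ are isometries. Define $\Delta_\sigma\colon A\to A\otimes A$ by
$$\Delta_\sigma(a)_{x,y}=W_{x,y}\circ UR(\sigma_x\triangleright y)\circ a_{x\otimes y}\circ W_{x,y}^\dagger.$$
For the datum constructed in §4, this is $\chi\Delta(a)$.

Let $z\in\mathcal Z$ be simple. Given a module-natural $f\colon zR\Rightarrow R$ and a natural $g\colon U\Rightarrow Uz$, define $O(f,g)\in A$ by
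$$O(f,g)_x=U(f_x)\circ g_{Rx}.$$

**Lemma 5.1.1.** *The map $O$ is an isomorphism*
$$\bigoplus_{z\in\operatorname{Irr}\mathcal Z}\operatorname{Hom}_{\mathcal D}(zR,R)\otimes\operatorname{Hom}(U,Uz)\xrightarrow{\ \sim\ }A.$$

*Proof.* Let $R^*$ be the two-sided adjoint of $R$, which is a module functor. By adjunction, $\operatorname{End}(UR)\cong\operatorname{Hom}(U,URR^*)$. Since $\mathcal Z$ is semisimple,
$$RR^*\cong\bigoplus_z\operatorname{Hom}_{\mathcal Z}(z,RR^*)\otimes z\cong\bigoplus_z\operatorname{Hom}_{\mathcal D}(zR,R)\otimes z.$$
Substituting this into the previous isomorphism gives $O$. ∎

Use the module structure of $z$ to identify $z(P(x)\triangleright n)$ with $P(x)\triangleright zn$. Define
$$\Xi^z_{x,n}=u_{x,zn}\circ(\sigma_x\triangleright zn)\circ z(u_{x,n}^\dagger)\colon\ zR(x)\otimes U(n)\longrightarrow R(x)\otimes U(zn).$$
This family is module-natural in $x$ and natural in $n$. So we may write
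$$\Xi^z=\sum_{i=1}^{r_z}f_i\otimes g_i,$$
where the $f_i\in\operatorname{Hom}_{\mathcal D}(zR,R)$ are linearly independent, and so are the $g_i\in\operatorname{Hom}(U,Uz)$. We have $r_z\geq1$, because $u$ is an isometry, $\sigma$ is invertible and $P$ is dominant.

**Construction 5.1.2.** For simple $z$, put $T^z_{ij}=O(f_j,g_i)$. For general $z$, let $T^z$ be the block sum of the tensors of its simple summands. Define
$$M^z_{ij}=\bigoplus_\alpha\mu_\alpha\otimes(T^z_{ij})_\alpha.$$

By Lemma 5.1.1, the elements $T^z_{ij}$ are linearly independent as $i$, $j$ and the simple object $z$ vary.

**Lemma 5.1.3.** *For simple $z$ and all $f,g$ as above,*
$$\Delta_\sigma\big(O(f,g)\big)=\sum_kO(f_k,g)\otimes O(f,g_k).\tag{10}$$
*In particular, $\Delta_\sigma(T^z_{ij})=\sum_kT^z_{ik}\otimes T^z_{kj}$.*

*Proof.* Put $n=Ry$. We use three identities:

- naturality of $g$ gives $g_{P(x)\triangleright n}\circ U(u^\dagger_{x,n})=Uz(u^\dagger_{x,n})\circ(g_{Rx}\otimes1)$;
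- module-naturality of $f$ gives $f_{x\otimes y}=P(x)\triangleright f_y$;
- naturality of $u$ gives $u_{x,n}\circ(P(x)\triangleright f_y)=(1\otimes U(f_y))\circ u_{x,zn}$.

Together they give
$$\Delta_\sigma\big(O(f,g)\big)_{x,y}=(1\otimes U(f_y))\circ U(\Xi^z_{x,Ry})\circ(g_{Rx}\otimes1).$$
Expanding $\Xi^z$ yields (10). ∎

### 5.2. Closing the chain

We identify $K_x$ with $\bigoplus_{n\in\operatorname{Irr}\mathcal N}\operatorname{Hom}(n,Rx)\otimes U(n)$ by $\xi\otimes\zeta\mapsto U(\xi)\zeta$. Composition with $u_{x,n}$ then defines an isometry $J_x\colon\mathcal H(P(x))\to K_x$, natural in $x$.

**Lemma 5.2.1.** *We have $\sum_i(T^z_{ii})_x=J_x\,\sigma_xO_z\,J_x^\dagger$.*

*Proof.* We may assume that $z$ is simple. Let $\xi\colon n\to Rx$ and $\zeta\in U(n)$. Insert $1_{zn}=\sum_{n',e}ee^\dagger$ to obtain
$$O(f,g)(\xi\otimes\zeta)=\sum_{n',e}\big(f_x\circ z(\xi)\circ e\big)\otimes U(e^\dagger)g_n\zeta .$$
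Take $(f,g)=(f_i,g_i)$ and sum over $i$. By the definition of $\Xi^z$ and naturality of $u$, the result is
$$\sum_{n',e}u_{x,n'}\circ(\sigma_x\triangleright e^\dagger)\circ z\big(u_{x,n}^\dagger\circ(\xi\otimes\zeta)\big)\circ e.$$
This is $J_x\sigma_xO_zJ_x^\dagger(\xi\otimes\zeta)$. ∎

### 5.3. Proof of Theorem B

*Every fixed point is some $M^z$.* Let $M$ be a fixed point, with the boundary datum constructed in §4. By (4), the map $\omega\mapsto M^\circ(\omega)$ is a representation of the algebra $A^*$ with product $\omega\omega'=(\omega\otimes\omega')\Delta_\sigma$. By canonical form, it is a direct sum of nonzero irreducible representations.

The tensors $T^z$, for simple $z$, define a homomorphism $A^*\to\bigoplus_z\operatorname{Mat}_{r_z}(\mathbb C)$. It is surjective because their entries are linearly independent. Let $\mathfrak J$ be its kernel. Applying (10) twice gives
$$(\mathrm{id}\otimes\Delta_\sigma)\Delta_\sigma\big(O(f,g)\big)=\sum_{i,j}O(f_i,g)\otimes T^z_{ij}\otimes O(f,g_j).$$
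By Lemma 5.1.1, it follows that $A^*\mathfrak JA^*=0$. So $\mathfrak J$ is nilpotent, and it acts as zero in every irreducible representation. Each block of $M^\circ$ is therefore similar to $T^z$ for some simple $z$. Together with (F1), this proves the first assertion.

*Every $M^z$ is a fixed point.* Let $\chi^\gamma_{\alpha\beta}$ be the action of $\sigma_\alpha\triangleright\beta$ on $V^\gamma_{\alpha\beta}=\operatorname{Hom}(\gamma,\alpha\otimes\beta)$. Lemma 5.1.3 gives (F3) for $T^z$, and (1) gives (F4).

The channel $\mathcal T$ measures the label $\gamma$, discards $I_\gamma$, and sends an operator $b$ on $K_\gamma$ to
$$m_\gamma^{-1}\bigoplus_{\alpha,\beta}\mu_\alpha\otimes\mu_\beta\otimes W_{\alpha,\beta}(\chi^\gamma_{\alpha\beta}\otimes b)W_{\alpha,\beta}^\dagger.$$
The channel $\mathcal S$ measures $\alpha,\beta$, applies $W_{\alpha,\beta}^\dagger$ and measures $\gamma$. It then discards $I_\alpha\otimes I_\beta\otimes V^\gamma_{\alpha\beta}$ and prepares $\mu_\gamma/m_\gamma$. On the orthogonal complement of the range of $W_{\alpha,\beta}$ it prepares a fixed state.

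By (1), the map $\mathcal T$ preserves the trace, and the two channels exchange $M^z_{ij}$ and $(M^z)^{(2)}_{ij}$.

*Formula (2).* Fix labels $\alpha_1,\dots,\alpha_N$, and put $x=\alpha_1\otimes(\cdots\otimes\alpha_N)$. Then $P(x)\cong P(\alpha_1)\otimes\cdots\otimes P(\alpha_N)$, and $\sigma_x$ acts on the last factor.

Iterate Lemma 5.1.3. Apart from the matrices $\mu_{\alpha_s}$, the corresponding block of $\rho_N$ is the operator
$$UR(\sigma_{\alpha_1}\triangleright\cdots\triangleright\sigma_{\alpha_{N-1}}\triangleright\alpha_N)\sum_i(T^z_{ii})_x,$$
conjugated by $N-1$ isometries $W$. Lemma 5.2.1 and naturality of $J_x$ now give (2). On this block, $J_N$ is $J_x$ followed by these $N-1$ isometries.

*Positivity.* The operator $\varpi^{\otimes N}$ is positive, invertible, and commutes with $O_z$. So $\rho_N\ge0$ exactly when $O_z\ge0$ on $\mathcal H(Y^{\otimes N})$. This holds for all $N$ if $[z]\ge0$.

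Conversely, the elements $\sum_iT^z_{ii}$, for simple $z$, are linearly independent. By Lemma 5.2.1, the \*-representation of $K_0(\mathcal Z)\otimes\mathbb C$ on $\mathcal H(Y)$ is therefore faithful. So $\rho_1\ge0$ implies $[z]\ge0$. ∎

**Examples 5.3.1.**

1. If $\mathcal D=\mathcal M=\mathcal N=\mathsf{Hilb}$ and $z=1$, then $\rho_N$ is a product of mixed states on the sites and on the bonds.
2. Take $\mathcal D=\mathcal M=\mathsf{Hilb}(\mathbb Z/2)$, $\mathcal N=\mathsf{Hilb}$, $P=\mathrm{id}$ and $z=1\oplus\mathrm{sgn}$, with trivial $U$ and $\sigma$ and with $\mu_\alpha=\tfrac12$. Then $\rho_N=2^{-N}(1+Z^{\otimes N})$, the boundary state of the toric code.
3. Closing the trace with a matrix that is scalar on each block of $M^z$ replaces $[z]$ in (2) by an arbitrary linear combination of its summands. This gives the usual string-net boundary operator $\sum_zd_zO_z$.

## 6. Applications

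### 6.1. Solutions of the pentagon equation

*Proof of Theorem C.* Let $\mathcal C$ be stationary, with positive idempotent $\sum_\alpha m_\alpha[\alpha]$. Define
$$K_x=\bigoplus_{\beta,\gamma}\operatorname{Hom}(\gamma,x\otimes\beta),\qquad A=\bigoplus_\alpha\operatorname{End}(K_\alpha).$$
Each $K_\alpha$ is nonzero, so $\mathcal C$ is equivalent to the category of $A$-modules.

The associator and the unitary decomposition
$$\operatorname{Hom}(\gamma,x\otimes(y\otimes\beta))\cong\bigoplus_\delta\operatorname{Hom}(\gamma,x\otimes\delta)\otimes\operatorname{Hom}(\delta,y\otimes\beta)$$
give isometries $K_{x\otimes y}\to K_x\otimes K_y$. By the pentagon equation, they define a coassociative \*-homomorphism $\Delta$. The tensor product of §3.1 is then the given one.

We have $Q=\sum_\delta r_\delta\otimes l_\delta$, where $r_\delta$ projects onto the summands with $\beta=\delta$ and $l_\delta$ projects onto those with $\gamma=\delta$. Each $r_\delta$ is nonzero by hypothesis. Each $l_\delta$ is nonzero because the idempotent has full support.

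Define $\Phi$ by (5) with $\chi=Q$. The proof of (R2) in Proposition 2.2.3 applies without change. If $(a\otimes1)Q=0$, then $ar_\delta=0$ for all $\delta$, so $a=0$. The same argument works on the other side, which proves (R3). Theorem 4.2.1 now applies. ∎

**Corollary 6.1.1.** *A finite semisimple C\*-monoidal category whose Grothendieck ring is a fusion ring is rigid.*

*Proof.* The normalized regular element of a fusion ring is a strictly positive idempotent, so Theorem C applies. When $\mathcal C$ has a unit, every right module functor $G$ is isomorphic to $L_{G(1)}$, and $P$ is a monoidal equivalence $\mathcal C\to\mathcal D$. ∎

This is the unitary case of the question whether weak rigidity, in the sense of Bakalov and Kirillov [BK01], implies rigidity. Etingof and Penneys settled the braided case [EP24].

### 6.2. Structure constants

The structure constants of [CPSV17] are $c^{(L)}_{\alpha\beta\gamma}=\operatorname{tr}\big((\chi^\gamma_{\alpha\beta})^L\big)$. Decompose $P=\bigoplus_pC_p\otimes p$ into simple module functors $p\colon\mathcal M\to\mathcal D$. Then $\sigma=\bigoplus_p\sigma_p\otimes1$ for positive-definite matrices $\sigma_p$ on the multiplicity spaces $C_p$. Proposition 4.4.2 gives the following.

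**Corollary 6.2.1.** *For every fixed point, after rescaling the tensors $M^\alpha$,*
$$c^{(L)}_{\alpha\beta\gamma}=\sum_p\operatorname{tr}(\sigma_p^L)\,\dim\operatorname{Hom}\big(\gamma,p(\alpha)\triangleright\beta\big).$$

Thus all dependence on $L$ comes from the spectra of positive matrices attached to single bonds. The remaining factors are fusion multiplicities.

### 6.3. The bulk

**Corollary 6.3.1.** *Let $M$ be a fixed point as in Theorem B. The category $\mathcal D$ constructed from $M$ determines a fully extended oriented $(2+1)$-dimensional unitary TQFT. This theory is unchanged when sites are blocked.*

*Proof.* Choose a spherical weight on $\mathcal D$, making it an H\*-multifusion category. By [Wes26], such a category determines a complete finite unitary disk-like 2-category, which extends to a unitary TQFT by the Unitary Walker Extension Theorem. By the classification in the same paper, the result depends up to isometric weak equivalence only on the Morita class of $\mathcal D$.

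By (F3), blocking changes the matrices $\mu_\alpha$ and leaves the tensors $M^\alpha$ unchanged. So it leaves $\Delta$, $\mathcal C$ and $\mathcal D$ unchanged. ∎
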